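\documentclass[12pt, notitlepage]{amsart}
\usepackage{latexsym, amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{nonumtheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bW}{\mathbf{W}}

\begin{document}

\title{A polynomial Freiman-Ruzsa theorem for the growth of sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The polynomial Freiman-Ruzsa conjecture predicts that a set $A$ of
doubling $K$ in an abelian group is covered by $K^{O(1)}$ translates
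of a set $S$ with $|S|\leq K^{O(1)}|A|$ and
$|nS|\leq n^{O(\log K)}|S|$ for all $n$. We prove this prediction in
every abelian group. Under the weaker hypothesis of large additive
energy, we find such a set $S$ capturing a polynomial proportion of
$A$, with the asymptotically optimal order of growth, which is that of
a Euclidean ball with the same energy. The proof rests on a rigidity
property of entropy under series and parallel sums.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $A$ is a finite nonempty subset of an abelian group $G$.
We write $nA=A+\cdots+A$ for its $n$-fold sumset and
$\sigma(A)=|2A|/|A|$ for its doubling. If $\sigma(A)\leq K$, then
Pl\"{u}nnecke's inequality gives $|nA|\leq K^n|A|$. The model examples
grow far more slowly. For a convex body in $\R^d$, which has doubling
$K=2^d$, the correct factor is $n^d=K^{\log_2n}$.

\begin{definition}[Polynomial growth]
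A finite set $S\subset G$ has relative polynomial growth of order $d$
if $|nS|\leq n^d|S|$ for every positive integer $n$.
\end{definition}

Sanders \cite{sanders}, following Green and Ruzsa, divides the proof
of Freiman's theorem into two halves. The first covers a set of small
doubling by a few translates of a set of relative polynomial growth.
The second places such a set inside a \emph{convex coset progression}
$\phi(\Z^r\cap Q)+H$, where $Q\subset\R^r$ is a symmetric convex body,
$\phi:\Z^r\to G$ is a homomorphism and $H$ is a finite subgroup. A
progression of this kind, of dimension $r$, has relative polynomial
growth of order $O(r)$. The best published bounds are due to Raghavan
\cite{raghavan}, and improve those of Sanders and Konyagin.

\begin{theorem}[Raghavan]
Suppose that $\sigma(A)\leq K$. For some $f=O(\log 3K\log\log 3K)$,
the set $A$ is covered by $e^f$ translates of a convex coset
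progression of dimension at most $f$ and size at most $e^f|A|$.
\end{theorem}

The polynomial Freiman-Ruzsa conjecture (PFR) asks for $f=O(\log 2K)$.
Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2} proved it in groups
of bounded exponent, but it is open in $\Z$. We establish the first
half of Freiman's theorem with the bounds that PFR predicts.

\begin{theorem}\label{thm:doubling}
Suppose that $\sigma(A)\leq K$, where $K\geq 2$. Then $A$ is covered
by $K^{O(1)}$ translates of a symmetric set of size at most
$K^{O(1)}|A|$ with relative polynomial growth of order $O(\log K)$.
Moreover, some $A'\subset A$ with $|A'|\geq K^{-O(1)}|A|$ satisfies
\[ |nA'|\leq K^{O(\log n)}|A'|\quad\text{for all }n\geq 2. \]
The implied constants are absolute.
\end{theorem}

Our main result starts from a weaker hypothesis. Let $E(A)$ be the
number of solutions in $A$ of $a_1+a_2=a_3+a_4$, and let
$e(A)=E(A)/|A|^3$ be the normalized additive energy. One always has
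$e(A)\geq 1/\sigma(A)$. We quote the partial converse in the form
proved by Reiher and Schoen \cite{reiher-schoen}.

\begin{theorem}[Balog-Szemer\'{e}di-Gowers]\label{thm:bsg}
If $e(A)\geq 1/K$, then some $A'\subset A$ satisfies
$|A'|\gg K^{-1/2}|A|$ and $|A'-A'|\ll K^4|A'|$.
\end{theorem}

What order of growth should a given energy guarantee? Shao \cite{shao}
answered the corresponding question for the rank of a progression. Let
$e_r=(4\sqrt3/9+o(1))^r$ be the normalized energy of a ball in $\R^r$.
He showed that if $G$ is torsion-free and $e(A)\geq e_{r+1}+\epsilon$,
then $c(r,\epsilon)|A|$ elements of $A$ lie in a progression of rank
at most $r$ and size at most $C(r,\epsilon)|A|$. His argument passes
through Freiman's theorem and does not give polynomial bounds. We show
that the ball remains asymptotically extremal when all losses must be
polynomial.

\begin{nonumtheorem}[Theorem \ref{thm:main}, simplified version]
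Suppose that $e(A)\geq(4\sqrt3/9)^d$ with $d\geq1$, and let
$\epsilon>0$. Then at least $C^{-d}|A|$ elements of $A$ lie in a set
of size at most $C^d|A|$ with relative polynomial growth of order
$(1+\epsilon)d$, where $C$ depends only on $\epsilon$.
\end{nonumtheorem}

The factor $1+\epsilon$ cannot be replaced by a constant less than
$1$. Indeed, the points of $\Z^r$ in a very large ball satisfy the
hypothesis with $d=(1+o(1))r$ as $r\to\infty$. Any fixed proportion of
them affinely spans $\R^r$, and a set containing $r+1$ affinely
independent points cannot have growth of order less than $r$.

We do not prove PFR itself, since we have not removed the logarithmic
losses from the second half of Freiman's theorem. Also, the proof uses
compactness and gives no explicit value for $C$.

Section 2 contains the full statement, the propositions behind it, and
some consequences.

\section{Statement of results}

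\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a constant $C$ with the following
property. Let $d\geq1$ be real, and let $A$ be a finite subset of an
abelian group with $e(A)\geq(4\sqrt3/9)^d$. Then there are a subset
$A'\subset A$ and a positive integer $m\leq C$ such that, with
$S=m(A'-A')$,
\[ |A'|\geq C^{-d}|A|,\qquad |S|\leq C^d|A|,\qquad
|nS|\leq n^{(1+\epsilon)d}|S|\quad\text{for all }n\geq1. \]
\end{theorem}

From now on $0<\epsilon<1$. Implied constants may depend on
$\epsilon$, but never on $G$, $A$ or $d$. Logarithms without a
subscript are natural.

\subsection{Outline of proof of Theorem \ref{thm:main}}

We work with Shannon entropy, and it is convenient to carry the
conditioning along with each random variable.

\begin{definition}[Noises]
Consider pairs $(x\mid w)$ of random variables with finite ranges,
where $x$ takes values in $G$. The law of $x$ given $w$, taken up to
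translation, is a random object. We identify two pairs when these
random objects have the same distribution. A noise is a pair
$X=(x\mid w)$ with $(-x\mid w)=(x\mid w)$. Its entropy $H(X)$ is the
conditional entropy $H(x\mid w)$.
\end{definition}

Any $x$ gives a noise $(\xi x\mid\xi)$, where $\xi$ is an independent
uniform sign. When $x$ is uniform on $A$ we call this noise $U_A$. For
independent representatives $X=(x\mid w)$ and $Y=(y\mid w')$, define
the \emph{series sum} and the \emph{parallel sum}
\[ X+Y=(x+y\mid w,w'),\qquad X\wedge Y=(x\mid x-y,w,w'). \]
Both operations are commutative and associative. We write $nX$ and
$X/n$ for the series sum and the parallel sum of $n$ copies of $X$.
Neither symbol ever denotes a dilation. Put
\[ \|X\|_Y=H(X+Y)-H(Y),\qquad
\Delta(X,Y)=\tfrac12(\|X\|_Y+\|Y\|_X),\qquad \delta(X)=\|X\|_X. \]
Thus $\Delta$ is the conditional entropic Ruzsa distance and
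$\delta(X)=H(2X)-H(X)$ is the entropic doubling.

The example to keep in mind, although it is not finitely supported, is
a spherical Gaussian in $\R^d$. It has $\delta=\frac d2\log2$, and
variances combine under $+$ and $\wedge$ as resistances do in series
and in parallel. Our first step finds a noise near $A$ whose doubling
is almost as small as this.

\begin{proposition}[From energy to entropic doubling]\label{prop:energy}
Suppose that $e(A)\geq(4\sqrt3/9)^d$ with $d\geq1$. Then there are a
set $A_0\subset A$ with $|A_0|\geq e^{-O(d)}|A|$ and a noise $Y$ with
\[ \delta(Y)\leq(1+\epsilon)\tfrac d2\log2,\qquad \Delta(Y,U_{A_0})=O(d). \]
\end{proposition}

Call a noise $X$ \emph{$\eta$-stable} if
\begin{equation}\label{eq:stable}
\|2X\|_{Y+Z}\leq\tfrac{1+\eta}{2}(\|X\|_Y+\|X\|_Z)
\quad\text{for all noises }Y,Z.
\end{equation}
A minimization argument replaces any noise by a nearby stable one
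(Lemma \ref{lem:stable}). The heart of the paper is that stability for
one fixed $\eta$ controls sums of every length.

\begin{proposition}[Growth of stable noises]\label{prop:growth}
There is $\eta=\eta(\epsilon)>0$ such that every $\eta$-stable noise
$X$ with $\delta(X)\leq D$ satisfies
\[ H(nX)\leq H(X)+(1+\epsilon)D\log_2n+O(D)\quad\text{for all }n\geq1. \]
\end{proposition}

Theorem \ref{thm:main} is then deduced by bounding $\log|n(A'-A')|$ by
the entropy of a sum of about $n^2$ copies of $X$.

The danger in Proposition \ref{prop:growth} is that the doubling might
increase slowly but steadily with the scale. To rule this out, define
a \emph{network} to be an expression $N$ in one variable built with
$+$ and $\wedge$, up to commutativity and associativity. Its
\emph{size} is the number of occurrences of the variable, and $N(Y)$
is its value at a noise $Y$. The network of size one is denoted by
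$\one$. The \emph{resistance} $\rho$ is given by
\[ \rho(\one)=1,\quad \rho(M+N)=\rho(M)+\rho(N),\quad
\rho(M\wedge N)^{-1}=\rho(M)^{-1}+\rho(N)^{-1}, \]
and we put $r(N)=\log_2\rho(N)$.

\begin{proposition}[Rigidity]\label{prop:rigid}
There is an absolute constant $C_0$ with the following property. Let
$Y$ be a noise, $a\in\R$ and $\omega\geq0$. Suppose that
\[ |\delta(N(Y))-\delta(Y)-a\,r(N)|\leq\omega \]
for every network $N$ of size at most $C_0$. Then $|a|\leq C_0\omega$
and
\[ |H(9Y)-2H(3Y)+H(Y)|\leq C_0\omega. \]
\end{proposition}

Its proof computes one combination of entropies in two ways. The
answers differ by a multiple of $a$, and the multiple is nonzero
because $3^5\neq2^8$.

\subsection{Connection with earlier entropy methods}

Lemma \ref{lem:basic}(1) below is the fibring inequality of
\cite{gmt,ggmt1}, and the penalized minimization in Lemma
\ref{lem:stable} comes from \cite{ggmt1}. The idea of deducing entropy
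growth from such a minimization is Raghavan's \cite{raghavan}. With
penalty $\eta$, his argument controls $H(nX)$ while $\log n\ll1/\eta$,
and the minimizer lies at distance $O(\eta^{-1}\log K)$ from $A$. He
needs $n$ to reach a power of $\log K$, which costs a factor
$\log\log K$. Proposition \ref{prop:rigid} is the new ingredient that
lets us keep $\eta$ fixed. We use no Fourier analysis, and no result
about groups of bounded exponent.

Several other devices have classical origins. Inequality
\eqref{eq:lehman} is an analogue of Lehman's inequality for resistors,
and \eqref{eq:stable} is modelled on Stam's inequality for Fisher
information \cite{stam}. The random process in Lemma \ref{lem:compare}
is Ar{\i}kan's polarization \cite{arikan}. Finally, as observed in
\cite{shao}, the number $4\sqrt3/9$ comes from the sharp
Hausdorff-Young inequality. Section \ref{sec:energy} recovers this
constant without an ambient Euclidean space, starting from an entropic
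form of Ball's inequality (see \cite{bcct}).

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
Since $e(A)\geq1/K$, Theorem \ref{thm:main} applies with
$\epsilon=1/2$ and $d=\log K/\log(3\sqrt3/4)$. We have
$|A+A'|\leq K^{O(1)}|A'|$. By Ruzsa's covering lemma
\cite[Lemma 2.14]{tao-vu}, $A$ is covered by $K^{O(1)}$ translates of
$A'-A'\subset S$. Also
$|nA'|\leq|nS|\leq n^{O(\log K)}K^{O(1)}|A'|$.
\end{proof}

\begin{corollary}\label{cor:rank}
Suppose that $e(A)\geq1/K$ with $K\geq2$. Then at least
$K^{-O(1)}|A|$ elements of $A$ lie in a translate of a set $S$ with
$|S|\leq K^{O(1)}|A|$ and
\[ \sigma(S)\leq K^{(1+\epsilon)\log4/\log(27/16)}. \]
If $G$ is torsion-free, then $S$ generates a group of rank at most
$(1+\epsilon)\log K/\log(3\sqrt3/4)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $d$ as above. The first claim is the
case $n=2$. If $S$ generates a group of rank $k$, then
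$|nS|\geq\binom{n+k}{k}$, and we let $n\to\infty$.
\end{proof}

The second claim contains the weak PFR theorem in $\Z^D$, which was
proved in \cite{gmt,ggmt1} by reduction to characteristic $2$. The
exponent $\log4/\log(27/16)=2.649\ldots$ is the lower bound recorded
in \cite{reiher-schoen} for what could replace the exponent $4$ in
Theorem \ref{thm:bsg}. The corollary does not settle that question,
because $S$ need not be a subset of $A$.

\section{Series and parallel sums}

\subsection{Basic inequalities}

Write $X\preceq X'$ if $X$ is obtained from $X'$ by adding
conditioning variables, in one or more steps. Entropy and both sums
are monotone for this order. The chain rule and symmetry give
\begin{equation}\label{eq:chain}
H(X+Y)+H(X\wedge Y)=H(X)+H(Y).
\end{equation}
Thus $\|X\|_Y=H(X)-H(X\wedge Y)\geq0$ and $\delta(X)=H(X)-H(X/2)$.
Since $x-y$ and $x'-y'$ determine $(x+x')-(y+y')$, we also have
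\begin{equation}\label{eq:lehman}
(X\wedge Y)+(X'\wedge Y')\preceq(X+X')\wedge(Y+Y').
\end{equation}

\begin{lemma}\label{lem:basic}
The following hold for all noises.
\begin{enumerate}
\item $\Delta(X+Y,X'+Y')+\Delta(X\wedge Y,X'\wedge Y')\leq\Delta(X,X')+\Delta(Y,Y')$.
In particular,
\[ \delta(X+Y)+\delta(X\wedge Y)\leq\min\{\delta(X)+\delta(Y),\,2\Delta(X,Y)\}. \]
\item $\|X\|_{Y+Z}\leq\|X\|_Y$ and $\|X\|_{Y\wedge Z}\leq\|X\|_Y+\|X\|_Z$.
\item $\|X\wedge Z\|_Y\leq\|X\|_Y$ and $\|X+Z\|_Y\leq\|X\|_Y+\|Z\|_Y$.
\item $\|nX\|_Y$ is nondecreasing and concave in $n\geq0$. Hence
$\|mX\|_{Y+nX}\leq\frac mn\|nX\|_Y$ for all $m,n\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:lehman} and \eqref{eq:chain},
\[ H(X+Y+X'+Y')+H((X\wedge Y)+(X'\wedge Y'))\leq H(X+X')+H(Y+Y'). \]
Another use of \eqref{eq:chain} gives (1). The special cases are
$(X',Y')=(X,Y)$ and $(Y,X)$.

Given the conditioning variables, $\|X\|_Y$ is the mutual information
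$I(x;x+y)$ and $\|X\|_{Y\wedge Z}$ is $I(x;x+y,x+z)$. So (2) follows
from data processing and the conditional independence of $x+y$ and
$x+z$ given $x$. Parts (3) and (4) follow from $X\wedge Z\preceq X$,
from (2), and from the identity $\|X+Z\|_Y=\|X\|_Y+\|Z\|_{X+Y}$.
\end{proof}

Note that $H(X)-H(Y)=\|X\|_Y-\|Y\|_X$. If $N$ has size $s$, it follows
from (2) and (3) that
\begin{equation}\label{eq:size}
|H(N(Y))-H(Y)|\leq s\,\delta(Y).
\end{equation}

Call a function $f$ on networks \emph{submodular} if
$f(M+N)+f(M\wedge N)\leq f(M)+f(N)$. The function
$N\mapsto\delta(N(Y))$ is submodular, while $r$ and $N\mapsto H(N(Y))$
satisfy this inequality with equality.

\begin{lemma}\label{lem:sub}
Let $f$ be submodular and $\omega\geq0$. If $f(N)\geq f(\one)-\omega$
for all $N$ of size at most $s$, then $|f(N)-f(\one)|\leq s\omega$ for
all such $N$.
\end{lemma}

\begin{proof}
Induction on $k\leq s$ gives $f(N)\leq f(\one)+(k-1)\omega$ for
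networks of size $k$.
\end{proof}

We shall use the following remark twice. If $f$ is a monotone function
on the positive integers with $f(2n)=f(n)+c$ and
$f(3n)=f(n)+c\log_23$ for all $n$, then
\begin{equation}\label{eq:dense}
f(n)=f(1)+c\log_2n,
\end{equation}
because the numbers $3^i/2^j$ are dense in $(0,\infty)$.

\begin{lemma}\label{lem:resist}
Let $v$ be a nonnegative function on networks with $v(2N)=v(N)/2$,
$v(3N)=v(N)/3$ and
\[ v(M\wedge N)\leq v(M)+v(N),\qquad
v(M+N)\leq\min\{v(M),\tfrac14(v(M)+v(N))\}. \]
Then $v(N)\leq v(\one)/\rho(N)$ for every $N$.
\end{lemma}

\begin{proof}
We have $v(nN)=v(N)/n$. This is trivial if $v(N)=0$, and otherwise it
follows from \eqref{eq:dense} for $\log v(nN)$. Next, if
$N=N_1+\cdots+N_n$, then $v(N)\leq n^{-2}\sum v(N_i)$. For powers of
two this follows by induction. For general $n$, take a power of two
$q>n$ and apply the known case to the $q$ summands on the right of
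\begin{equation}\label{eq:cauchy}
qN=nN_1+\cdots+nN_n+\underbrace{N+\cdots+N}_{q-n}.
\end{equation}
Now let $M,N$ be any networks, and write $\rho(M)/\rho(N)=k/l$ with
positive integers $k,l$. Apply the bound just proved to the $k+l$
summands, all of equal resistance, in
\begin{equation}\label{eq:split}
kl(M+N)=k(lM)+l(kN).
\end{equation}
This gives $v(M+N)\leq(k^2v(M)+l^2v(N))/(k+l)^2$. The lemma follows by
induction on the size.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

We identify a network with its value at $Y$. Only networks of bounded
size will occur. The symbols $\approx$, $\lesssim$ and $\gtrsim$
denote relations that hold up to an additive error $O(\omega)$, with
an absolute constant. Put $\lambda=\log_23$ and
\[ \Phi(N)=H(N)-\delta(Y)r(N)-\tfrac a2r(N)^2. \]
The hypothesis gives
\begin{equation}\label{eq:phi2}
\Phi(2N)\approx\Phi(N/2)\approx\Phi(N)-a/2.
\end{equation}
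With $\theta=\rho(M)/(\rho(M)+\rho(N))$, identity \eqref{eq:chain}
becomes
\begin{equation}\label{eq:phichain}
\Phi(M+N)+\Phi(M\wedge N)=\Phi(M)+\Phi(N)-a\log_2\theta\,\log_2(1-\theta).
\end{equation}

We use only commutativity, associativity, monotonicity,
\eqref{eq:chain}, \eqref{eq:lehman} and the hypothesis. All of these
are preserved if we interchange $+$ and $\wedge$, reverse $\preceq$,
and change the signs of $H$, $r$ and $a$. This operation fixes
$\delta$ and changes the sign of $\Phi$. So every inequality we prove
has a valid \emph{dual}.

\smallskip
\emph{Step 1: powers of two commute with both sums.}
Write $M\sim M'$ if $M\preceq M'$, $\rho(M)=\rho(M')$ and
$H(M)\approx H(M')$. Then also $M+N\sim M'+N$ and
$M\wedge N\sim M'\wedge N$, since the two differences of entropies are
nonnegative and add up to $H(M')-H(M)$. Moreover
\[ 2(M\wedge N)\sim2M\wedge2N,\qquad M/2+N/2\sim(M+N)/2. \]
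Indeed, in both cases the order is \eqref{eq:lehman}, and by
\eqref{eq:chain} the entropies differ by
$\delta(M)+\delta(N)-\delta(M+N)-\delta(M\wedge N)\approx0$. By
induction, for bounded $n$ and a bounded power of two $q$,
\begin{equation}\label{eq:commute}
q(N/n)\sim(qN)/n,\qquad n(N/q)\sim(nN)/q.
\end{equation}

\smallskip
\emph{Step 2: concavity.}
If $N_1,\cdots,N_n$ have equal resistance, then
\begin{equation}\label{eq:concave}
\Phi(N_1+\cdots+N_n)\gtrsim\frac1n\sum_{i=1}^n\Phi(nN_i).
\end{equation}
For $n=2$ this says that
$2\Delta(N_1,N_2)\gtrsim\delta(N_1)+\delta(N_2)$, which follows from
Lemma \ref{lem:basic}(1) and the hypothesis. Using \eqref{eq:phi2}, we
obtain it for powers of two by induction, and then for general $n$
from \eqref{eq:cauchy}.

\smallskip
\emph{Step 3: the numbers $3$ and $9$.}
Let $q=2^j$ with $j\in\{1,3\}$, and let $n=q+1$. We claim that
\begin{equation}\label{eq:P}
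\Phi(nN)+\Phi(N/n)-2\Phi(N)\approx-ac_n,\qquad
c_n=(\log_2n)(\log_2n-j)+j-\frac jn.
\end{equation}
Let $M=(qN)/q$, which has the same resistance as $N$. Note that
$qN\wedge M=(qN)/n$. By \eqref{eq:phi2} and \eqref{eq:commute},
\begin{align*}
\Phi(qN)&\approx\Phi(N)-aj/2, & \Phi(M)&\approx\Phi(N)-aj,\\
\Phi(qN\wedge M)&\approx\Phi(N/n)-aj/2, & \Phi(nM)&\approx\Phi(nN)-aj.
\end{align*}
Hence \eqref{eq:phichain} gives
\[ \Phi(qN+M)\approx2\Phi(N)-\Phi(N/n)-aj-a(\log_2n)(\log_2n-j), \]
whereas \eqref{eq:concave} gives $\Phi(qN+M)\gtrsim\Phi(nN)-aj/n$.
This proves \eqref{eq:P} with $\lesssim$. The reverse inequality is
its dual.

\smallskip
\emph{Step 4: the number $4$.}
We claim that
\begin{equation}\label{eq:R}
\Phi(3(N/3))\approx\Phi((3N)/3)\approx\Phi(N)-\tfrac83(\lambda-1)a.
\end{equation}
Let $M=3(N/3)$. By \eqref{eq:lehman} we have
$3(N/4)\preceq3N\wedge M$. Hence
$\Phi(3N\wedge M)\gtrsim\Phi(3N)-a$, by \eqref{eq:commute} and
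\eqref{eq:phi2}. Now \eqref{eq:concave} and \eqref{eq:phichain} give
\[ \tfrac34\Phi(N)+\tfrac14\Phi(M)-a\lesssim\Phi(3N+M)
\lesssim\Phi(M)+a-2a(2-\lambda). \]
So $\Phi(3(N/3))\gtrsim\Phi(N)-\frac83(\lambda-1)a$. The dual
inequality is $\Phi((3N)/3)\lesssim\Phi(N)-\frac83(\lambda-1)a$. Since
$3(N/3)\preceq(3N)/3$, the claim follows.

\smallskip
\emph{Step 5: comparison.}
Let $P_n(N)$ be the left side of \eqref{eq:P}. Expanding, we find that
\[ P_3(3Y)+P_3(Y/3)+2P_3(Y)-P_9(Y)=\Phi((3Y)/3)+\Phi(3(Y/3))-2\Phi(Y). \]
Here $c_3=\lambda^2-\lambda+\frac23$ and
$c_9=4\lambda^2-6\lambda+\frac83$, so the left side is
$\approx-2\lambda a$. By \eqref{eq:R} the right side is
$\approx-\frac{16}3(\lambda-1)a$. Therefore $(5\lambda-8)a\approx0$.
As $3^5\neq2^8$, we conclude that $a\approx0$.

It follows that $P_3(3Y)\approx0$ and $\Phi((3Y)/3)\approx\Phi(Y)$.
Together these give $H(9Y)-2H(3Y)+H(Y)\approx0$. \qed

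\subsection{Flat noises}

In the arguments by contradiction below, the group, the noises and the
parameters depend on an index $\nu\to\infty$, to which $o(\cdot)$
refers. Networks do not depend on $\nu$ unless we say so, and implied
constants may depend on them. There are countably many networks, so we
may pass to subsequences along which bounded quantities indexed by
networks all converge.

For $D>0$, call $Y$ \emph{flat at scale $D$} if $\delta(Y)=O(D)$ and
$\delta(N(Y))=\delta(Y)+o(D)$ for every network $N$. A flat noise has
the entropies of a Gaussian.

\begin{lemma}\label{lem:flat}
If $Y$ is flat at scale $D$, then for every network $N$,
\[ H(N(Y))=H(Y)+\delta(Y)r(N)+o(D). \]
\end{lemma}

\begin{proof}
By \eqref{eq:size} we may assume that $c=\lim\delta(Y)/D$ and all the
limits $h(N)=\lim(H(N(Y))-H(Y))/D$ exist. We must show that
$\Phi=h-cr$ vanishes.

We have $h(2N)=h(N)+c$, and $h(nN)$ is nondecreasing in $n$. By
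Proposition \ref{prop:rigid}, $h(3^iN)$ is an affine function of $i$.
Comparison with powers of two shows that its slope is $c\log_23$. So
$\Phi(nN)=\Phi(N)$ by \eqref{eq:dense}. The proof of
\eqref{eq:concave} now applies to all $n$, with $a=0$ and no error.
Together with \eqref{eq:split}, it gives
\begin{equation}\label{eq:epi}
\Phi(M+N)\geq\frac{\rho(M)\Phi(M)+\rho(N)\Phi(N)}{\rho(M)+\rho(N)}.
\end{equation}

Put $J(N)=h(\one+N)-h(N)$, which is the limit of $\|Y\|_{N(Y)}/D$, and
let $v(N)=\limsup_{m\to\infty}mJ(mN)$. We check the hypotheses of
Lemma \ref{lem:resist}. Since $J(M+N)\leq J(M)$, we have
$v(M+N)\leq v(M)$ and $v(nN)=v(N)/n$. The networks
$m(M\wedge N)\preceq mM\wedge mN$ have the same value of $h$, by
\eqref{eq:chain}. Hence
\[ J(m(M\wedge N))\leq J(mM\wedge mN)\leq J(mM)+J(mN), \]
and $v(M\wedge N)\leq v(M)+v(N)$. Lastly, Lemma \ref{lem:basic}(1)
gives $h(M+N)\geq\frac12(h(M)+h(N))+c$ for all $M,N$. Writing
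$\mathbf 2=\one+\one$ and using \eqref{eq:chain} and
\eqref{eq:lehman}, we obtain
\begin{align*}
J(M+N)&=h(\mathbf 2+2M+2N)-h(2M+2N)\\
&\leq h(\mathbf 2)-h((\one\wedge2M)+(\one\wedge2N))
\leq\tfrac12(J(2M)+J(2N)).
\end{align*}
So $v(M+N)\leq\frac14(v(M)+v(N))$. Since $v(\one)=c/\log2$, these
bounds show that $v$ is finite, and Lemma \ref{lem:resist} gives
$\rho(N)v(N)\leq c/\log2$.

On the other hand, \eqref{eq:epi} gives
\[ J(mN)\geq c\log_2\Big(1+\frac1{m\rho(N)}\Big)-\frac{\Phi(N)}{1+m\rho(N)}, \]
so $\rho(N)v(N)\geq c/\log2-\Phi(N)$. Thus $\Phi(N)\geq0=\Phi(\one)$
for all $N$, and $\Phi=0$ by Lemma \ref{lem:sub}.
\end{proof}

A flat noise also has the least doubling in its neighbourhood.

\begin{lemma}\label{lem:compare}
Let $Y$ be flat at scale $D$. If $\Delta(Y,Z)$ and $\Delta(Y,Z')$ are
$O(D)$, then $\Delta(Z,Z')\geq\delta(Y)-o(D)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}, both $Z+Z'$ and $Z\wedge Z'$ are at distance
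$O(D)$ from $Y$, and the average of their doublings is at most
$\Delta(Z,Z')$. So it suffices to prove that
$\delta(Z)\geq\delta(Y)-o(D)$.

Fix $m\geq2$, let $T=m^3$, and take independent uniform signs
$\xi_1,\cdots,\xi_T$. Let $Y_0=Y$, and let $Y_t$ be $2Y_{t-1}$ or
$Y_{t-1}/2$ according as $\xi_t$ is $1$ or $-1$. Define $Z_t$ with the
same signs. Lemma \ref{lem:basic}(1) gives
$\E\delta(Z_t)\leq\delta(Z)$ and $\E\Delta(Y_t,Z_t)\leq\Delta(Y,Z)$.
Thus $V_t=H(Y_t)-H(Z_t)$ satisfies $\E|V_T|\leq2\Delta(Y,Z)$, and
\[ V_t-V_{t-1}=\xi_t(\delta(Y_{t-1})-\delta(Z_{t-1})). \]
Let $f$ be the point of $[-m^2,m^2]$ nearest to $\xi_1+\cdots+\xi_T$,
and put $p_t=\E(\xi_tf\mid\xi_1,\cdots,\xi_{t-1})$. Then $\E f=0$ and
$0\leq p_t\leq1$. Chebyshev's inequality gives $\E p_t\geq1-1/m$.
Therefore
\begin{align*}
2m^2\Delta(Y,Z)\geq\E(fV_T)
&=\sum_{t=1}^T\E\big(p_t(\delta(Y_{t-1})-\delta(Z_{t-1}))\big)\\
&\geq m^3\big((1-1/m)\delta(Y)-\delta(Z)\big)-o(D).
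\end{align*}
Divide by $m^3$ and take $m$ arbitrarily large.
\end{proof}

\section{From additive energy to entropic doubling}\label{sec:energy}

In this section we prove Proposition \ref{prop:energy}. It is enough
to do so with $O(\epsilon)$ in place of $\epsilon$, the constant being
absolute. Put $K=(3\sqrt3/4)^d>5/4$.

\subsection{Reduction to small doubling}

Theorem \ref{thm:bsg} by itself may lose too much energy, so we
enlarge the subset it provides.

\begin{lemma}\label{lem:local}
There is $A_0\subset A$ with $|A_0|\geq K^{-O(1)}|A|$,
$|A_0\pm A_0|\leq K^{O(1)}|A_0|$ and $e(A_0)\geq K^{-1-2\epsilon}$.
\end{lemma}

\begin{proof}
Choose a nonempty $B\subset A$ maximizing $E(B)/|B|^2$. Then
$|B|\geq|A|/K$ and $e(B)\geq1/K$. For $B'\subset B$, maximality gives
$E(B\setminus B')\leq(1-|B'|/|B|)E(B)$. So at least $|B'||B|^2/K$
additive quadruples in $B$ have an entry in $B'$.

By Theorem \ref{thm:bsg} and the Pl\"{u}nnecke-Ruzsa inequalities,
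some $B_0\subset B$ has $|B_0|\geq K^{-O(1)}|B|$ and
$|B_0\pm B_0|\leq K^{O(1)}|B|$. Choose $\theta=K^{-O(1)}$ with
$12\sqrt\theta\,|B|\leq(1-K^{-\epsilon})|B_0|/K$. Given $B_j$, keep
adjoining to it sets $B\cap(x+B_j)$ that contain at least $\theta|B|$
new elements, and call the final result $B_{j+1}$. This set is covered
by at most $1+1/\theta$ translates of $B_j$, and
$R=B\setminus B_{j+1}$ satisfies
\[ \sum_x|R\cap(x-B_j)|^2=\sum_x|R\cap(x+B_j)|^2\leq\theta|B|^3. \]
By Cauchy-Schwarz, at most $12\sqrt\theta\,|B|^3$ additive quadruples
in $B$ have one entry in $B_j$ and another in $R$. Hence
$E(B_{j+1})\geq K^{-1-\epsilon}|B_j||B|^2$. For some $j=O(1)$ we have
$|B_{j+1}|\leq K^\epsilon|B_j|$, and we take $A_0=B_{j+1}$.
\end{proof}

\subsection{A flat noise on additive quadruples}

Let $\Gamma$ be the subgroup of $G^4$ on which the coordinates sum to
zero, and let $\pi:\Gamma\to G$ be the first coordinate. For a noise
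$\bZ$ in $\Gamma$ that is invariant under permutations of the
coordinates, put
\[ \kappa(\bZ)=3H(\pi\bZ)-H(\bZ). \]
This is nonnegative, as three coordinates determine the fourth. The
map $\pi$ commutes with $+$, and
$\pi(\bZ\wedge\bZ')\preceq\pi\bZ\wedge\pi\bZ'$. So by \eqref{eq:chain}
the function $N\mapsto\kappa(N(\bZ))$ is submodular.

Take a uniform additive quadruple in $A_0$ and form
$(a_1,a_2,-a_3,-a_4)$. Apply a random permutation of the coordinates
and a random overall sign, and condition on both. This gives an
invariant noise $\bX$ in $\Gamma$ with $H(\bX)=\log E(A_0)$. By Lemma
\ref{lem:local},
\[ \kappa(\bX)\leq(1+2\epsilon)\log K,\qquad \delta(\bX)=O(d). \]

\begin{lemma}\label{lem:flatten}
For each integer $\nu\geq2$ there is a network of size $O_\nu(1)$,
depending on $\bX$, whose value $\bY$ at $\bX$ has the following
properties. We have $\delta(\bY)=O(d)$ and
$\kappa(\bY)\leq\kappa(\bX)+\epsilon d+d/\nu$. For every $N$ of size
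at most $\nu$,
\[ \delta(N(\bY))=\delta(\bY)+O(d/\nu),\qquad
\kappa(N(\bY))=\kappa(\bY)+O(d/\nu). \]
\end{lemma}

\begin{proof}
Let $f$ be a nonnegative combination of $\kappa$ and $\delta$. Given
$s$ and a starting noise $\bZ$ with $f(\bZ)=O(d)$, replace $\bZ$ by
$N(\bZ)$, with $N$ of size at most $s$, for as long as this lowers $f$
by more than $d/(s\nu)$. The process stops after $O(s\nu)$ steps. By
Lemma \ref{lem:sub}, networks of size at most $s$ then change $f$ by
at most $d/\nu$.

Fix $\mu=\mu(\epsilon)\in(0,1)$ with $\mu\delta(\bX)\leq\epsilon d$.
Run the process from $\bX$ with $f=\kappa+\mu\delta$ and a parameter
$s=s_1$. The result $\bY_1$ has $\delta(\bY_1)=O(d)$, whatever $s_1$
is. Run it again from $\bY_1$ with $f=\delta$ and $s=\nu$. The result
$\bY$ is the value at $\bY_1$ of a network of size at most some
$s_2=\nu^{O(\nu^2)}$ that does not depend on $s_1$. The choice
$s_1=\nu s_2$ gives all the claims.
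\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Let $Y=\pi\bY$. Since $\|\pi\bX\|_{U_{A_0}}=O(d)$, Lemma
\ref{lem:basic}(3) gives $\|Y\|_{U_{A_0}}=O_\nu(d)$. By
\eqref{eq:size}, $H(Y)\geq H(\bY)/3\geq\log|A_0|-O_\nu(d)$. Hence
$\Delta(Y,U_{A_0})=O_\nu(d)$.

We claim that
\begin{equation}\label{eq:young}
\delta(Y)\log_2(27/16)\leq\kappa(\bY)+\epsilon d
\end{equation}
for some $\nu$ depending only on $\epsilon$. Since
$\log K=\frac d2\log(27/16)$, this will finish the proof. If the claim
fails, choose a counterexample for each $\nu$. Along this sequence
$\bY$ is flat at scale $d$. Put $c=\delta(\bY)/3$ and $h(n)=H(nY)$.
Since $3h(n)=H(n\bY)+\kappa(n\bY)$, Lemma \ref{lem:flat} gives
\[ h(n)=h(1)+c\log_2n+o(d) \]
for each fixed $n$. In particular $\delta(Y)=c+o(d)$.

Take four independent copies $(y_i\mid w_i)$ of $nY$, let
$y=y_1+\cdots+y_4$, and define a noise in $\Gamma$ by
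\[ \bW_n=\big((y_1-y,y_2,y_3,y_4)\mid y,w_1,\cdots,w_4\big). \]
Then $\bW_m+\bW_n\preceq\bW_{m+n}$. The chain rule and subadditivity
of entropy give
\begin{equation}\label{eq:W}
H(\bW_n)=4h(n)-h(4n),\qquad H(m\bY+\bW_n)\leq4h(m+n)-h(4n).
\end{equation}
For the second relation, note that adding an element of $\Gamma$ to
$(y_1,\cdots,y_4)$ leaves the sum of the coordinates equal to $y$. It
follows that $\|\bY\|_{\bW_n}$ and $H(\bW_n)-H(\bY)$ are $O(d)$. So
$\bW_n$ is at distance $O(d)$ from $\bY$, as is any fixed series sum
of such noises and copies of $\bY$.

Let $m_j=2^{j+2}$, and define
\[ \bZ_0=3\bY,\qquad \bZ_{j+1}=\bZ_j+\bW_{m_j},\qquad
\gamma_j=H(\bZ_j)-H(\bW_{m_j}). \]
Lemma \ref{lem:compare} gives $\Delta(\bZ_j,\bW_{m_j})\geq3c-o(d)$,
while $H(\bW_{2m_j})=H(\bW_{m_j})+3c+o(d)$. Hence
$\gamma_{j+1}\geq\gamma_j/2-o(d)$. For $j\geq1$ we have
$\bZ_j\preceq3\bY+\bW_{m_j-4}$, so \eqref{eq:W} gives
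\[ \gamma_j\leq4c\log_2(1-1/m_j)-c\log_2(1-4/m_j)+o(d)
\leq C_14^{-j}c+o(d), \]
with $C_1$ absolute. Thus $\gamma_0\leq C_12^{-j}c+o(d)$ for every
$j$. But
\[ \gamma_0=3h(3)-\kappa(3\bY)-4h(4)+h(16)=c\log_2(27/16)-\kappa(\bY)+o(d). \]
So \eqref{eq:young} holds for large $\nu$, a contradiction.
\end{proof}

\section{Growth of stable noises}

In this section we prove Proposition \ref{prop:growth}. A series sum
of $\eta$-stable noises is $\eta$-stable, because
\[ \|2(X+X')\|_{Y+Z}=\|2X\|_{Y+Z}+\|2X'\|_{(X+Y)+(X+Z)}. \]
Taking $Y=Z$ in \eqref{eq:stable}, we see that every $\eta$-stable $P$
satisfies
\begin{equation}\label{eq:add}
\delta(Z+P)-\delta(Z)=\|2P\|_{2Z}-\|P\|_Z\leq\eta\|P\|_Z.
\end{equation}

\subsection{A minimization problem}

We always have $H(nX)\leq H(X)+nD$. So it suffices to prove, for
$D>0$, small $\eta$ and all large integers $T$, that
$H(2^TX)\leq H(X)+(1+5\epsilon)DT$. Suppose not. Then for each $\nu$
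there is a counterexample with $\eta=8^{-\nu}$ and $T\geq8^\nu$.
Changing the unit of entropy, we assume that $D=1$. Put
$\alpha=4^{-\nu}$.

For a noise $Y$ and an integer $1\leq n\leq2^T$, write $t=\log_2n$,
$L=(1+\epsilon)T-t$ and $g(t)=\epsilon e^{-t/\nu}$. Define
\[ \beta=\delta(Y)+\alpha\|nX\|_Y+g(t),\qquad
F(Y,n)=H(Y)-H(X)+L\beta-\epsilon t. \]
Informally, $Y$ absorbs $n$ copies of $X$, and $F$ estimates the
entropy reached if growth continues from there at the rate
$\delta(Y)$. Note that $L\geq\epsilon T$, and that
\[ \alpha\to0,\qquad \eta/\alpha\to0,\qquad \alpha L\to\infty. \]

Let $\nu$ be large. For $1\leq n'\leq\alpha Ln/4$ we have
\[ H(n'X)\leq H(Y)+\lceil n'/n\rceil\,\|nX\|_Y\leq H(Y)+L\beta/2, \]
and therefore
\begin{equation}\label{eq:Flower}
F(Y,n)\geq H(n'X)-H(X)+L\beta/2-\epsilon T.
\end{equation}
In particular $F$ is bounded below. From now on, fix a pair $(Y,n)$ at
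which $F$ is within $1/\nu$ of its infimum. Comparison with $(X,1)$
gives $F(Y,n)\leq(1+4\epsilon)T$. So \eqref{eq:Flower} with $n'=1$
shows that $\beta=O(1)$.

The chosen $n$ is far from both ends of its range. Since $X$ is a
counterexample, \eqref{eq:Flower} cannot hold with $n'=2^T$. Hence
$2^T/n>\alpha L/4\to\infty$. Also $n\to\infty$. Indeed, suppose that
$n$ is bounded along a subsequence, and replace it by $2^\nu$. This
raises $\|nX\|_Y$ by at most $2^\nu\delta(X)$, and so it lowers
$\beta$ by at least $\epsilon(1-e^{-1})-o(1)$. It then lowers $F$ by
$\gg T$, which is impossible.

Put
\[ P=nX,\qquad b=\alpha\|P\|_Y,\qquad
a=\frac{b+g(t)+\epsilon}{L}+\frac{g(t)}{\nu}. \]
Then $\epsilon/L\leq a=o(1)$. Let $(Y',n')$ be any pair with
$\tau=\log_2(n'/n)=O(1)$. It is admissible for large $\nu$. If
$\beta'$ denotes its value of $\beta$, the choice of $(Y,n)$ gives
\[ H(Y')-H(Y)+(L-\tau)(\beta'-\beta)-\tau\beta-\epsilon\tau\geq-1/\nu. \]
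Since $g(t)-g(t+\tau)=\tau g(t)/\nu+o(a)$, this rearranges to
\begin{multline}\label{eq:min}
\delta(Y')+\alpha\|n'X\|_{Y'}\\
\geq\delta(Y)+b+a\tau-\frac{H(Y')-H(Y)-\tau\delta(Y)}{L-\tau}-o(a).
\end{multline}

\subsection{Proof of Proposition \ref{prop:growth}}

We show that $\delta(N(Y))=\delta(Y)+a\,r(N)+o(a)$ for every network
$N$. Since $a>0$, this contradicts Proposition \ref{prop:rigid}.

\smallskip
\emph{Step 1: $b=O(a)$.}
Use \eqref{eq:min} with $Y'=Y+P$ and $n'=\lfloor n/2\rfloor$. By
\eqref{eq:add} and Lemma \ref{lem:basic}(4), the left side is at most
$\delta(Y)+(\eta/\alpha+1/2)b$. As $H(Y')-H(Y)=b/\alpha$, the right
side is at least $\delta(Y)+(1-o(1))b-O(a)$. Hence $b=O(a)$.

\smallskip
\emph{Step 2: $Y$ is flat.}
Let $Z$ be obtained from $Y$ by a fixed expression involving $+$,
$\wedge$ and the addition of $P$. Lemma \ref{lem:basic} gives
\[ \|P\|_Z=O(a/\alpha),\qquad H(Z)-H(Y)\leq\|Z\|_Y=O(1+a/\alpha). \]
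So \eqref{eq:min} with $Y'=Z$ and $n'=n$ gives
$\delta(Z)\geq\delta(Y)-O(a)$. The matching upper bound follows by
induction on the expression, using this lower bound, Lemma
\ref{lem:basic}(1) and \eqref{eq:add}. Thus
\begin{equation}\label{eq:class}
\delta(Z)=\delta(Y)+O(a)
\end{equation}
for all such $Z$. In particular $Y$ is flat at scale $1$.

\smallskip
\emph{Step 3: networks absorb $X$ in proportion to their resistance.}
Pass to a subsequence along which all the limits
\[ u(N,s)=\lim_{\nu\to\infty}\frac\alpha a\|sP\|_{N(Y)}\qquad(s=1,2,\cdots) \]
exist. By concavity, $u(N,s)/s$ decreases to a limit $v(N)$ as
$s\to\infty$.

The identity in \eqref{eq:add} and the estimate \eqref{eq:class} give
$u(2N,2s)=u(N,s)$, since $\alpha\to0$. By \eqref{eq:class},
Proposition \ref{prop:rigid} applies with slope zero and error $O(a)$
to both $3^iN(Y)$ and $3^i(N(Y)+sP)$. Subtracting the two conclusions
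shows that $u(3^iN,3^is)$ is an affine function of $i\geq0$. It is
also bounded, for if $2^j\leq3^i<2^{j+1}$, then
\[ 0\leq u(3^iN,3^is)\leq u(2^jN,2^{j+1}s)=u(N,2s). \]
So it is constant. Thus $v(2N)=v(N)/2$ and $v(3N)=v(N)/3$.

The other hypotheses of Lemma \ref{lem:resist} follow from Lemma
\ref{lem:basic}(2) and the $\eta$-stability of $sP$. Hence
\begin{equation}\label{eq:v}
\rho(N)v(N)\leq v(\one)\leq u(\one,1)=\lim b/a.
\end{equation}

\smallskip
\emph{Step 4: the slope.}
Fix $N$ and $s$. Use \eqref{eq:min} with $Y'=N(Y)+sP$ and
$n'=\lfloor\rho(N)n\rfloor$, so that $\tau=r(N)+o(1)$. By
\eqref{eq:add} and Lemma \ref{lem:basic}(4),
\[ \delta(Y')\leq\delta(N(Y))+o(a),\qquad
\alpha\|n'X\|_{Y'}\leq a\rho(N)\frac{u(N,s)}s+o(a). \]
By Lemma \ref{lem:flat},
\[ H(Y')-H(Y)-\tau\delta(Y)=O(a/\alpha)+o(1)=o(aL). \]
Substituting these estimates gives
\[ \liminf_{\nu\to\infty}\frac{\delta(N(Y))-\delta(Y)}a
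\geq r(N)+u(\one,1)-\rho(N)\frac{u(N,s)}s. \]
Letting $s\to\infty$ and using \eqref{eq:v}, we get
$\delta(N(Y))\geq\delta(Y)+a\,r(N)-o(a)$. Lemma \ref{lem:sub}, applied
to $N\mapsto\delta(N(Y))-a\,r(N)$, supplies the reverse inequality.
This is the required contradiction. \qed

\section{Proof of Theorem \ref{thm:main}}

\subsection{Finding a stable noise}

\begin{lemma}\label{lem:stable}
Let $Y_0$ and $U$ be noises, let $\eta>0$, and put
$k=\delta(Y_0)+2\eta\Delta(Y_0,U)$. There is an $\eta$-stable noise
$X$ with $\delta(X)\leq(1+\eta)k$ and $\Delta(X,U)\leq k/\eta$.
\end{lemma}

\begin{proof}
Fix a finite symmetric set $\Omega$ containing the range of a
representative of $Y_0$. Among pairs of noises that have
representatives with values in $\Omega$, minimize
\[ \Delta(X_1,X_2)+\eta\Delta(X_1,U)+\eta\Delta(X_2,U). \]
Each value of this functional is an average of its values at pairs of
noises of the form $(\xi x\mid\xi)$ with $x\in\Omega$. So the minimum
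is attained, by compactness, and it is at most $k$. Let $X=X_1+X_2$.
By Lemma \ref{lem:basic},
$\Delta(X,U)\leq\Delta(X_1,U)+\Delta(X_2,U)\leq k/\eta$.

For any noises $Y$ and $Z$, the pair $(X_1\wedge Y,X_2\wedge Z)$ is a
competitor. Monotonicity gives
$\Delta(X_1\wedge Y,U)\leq\Delta(X_1,U)+\frac12\|X_1\|_Y$, and
likewise for $X_2$. By \eqref{eq:lehman} and minimality,
\begin{equation}\label{eq:pair}
\|X\|_{Y+Z}\leq H(X)-H((X_1\wedge Y)+(X_2\wedge Z))
\leq\tfrac{1+\eta}2(\|X_1\|_Y+\|X_2\|_Z).
\end{equation}
Adding to \eqref{eq:pair} the same inequality for the pair
$(Z+X_2,Y+X_1)$ gives \eqref{eq:stable}. Taking $(Y,Z)=(X_2,X_1)$ in
\eqref{eq:pair} gives $\delta(X)\leq(1+\eta)\Delta(X_1,X_2)$.
\end{proof}

Apply Proposition \ref{prop:energy}, then Lemma \ref{lem:stable} with
$U=U_{A_0}$ and $\eta$ sufficiently small in terms of $\epsilon$, and
then Proposition \ref{prop:growth}. We obtain a noise $X=(x\mid w)$
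with $\Delta(X,U_{A_0})=O(d)$ and
\begin{equation}\label{eq:ent}
H(nX)\leq H(X)+(1+5\epsilon)\tfrac d2\log n+O(d)\quad\text{for all }n\geq1.
\end{equation}
In particular $H(X)\leq\log|A|+O(d)$.

\subsection{From entropy to sumsets}

For $j\geq1$ let $n_j=j^32^j$. Concavity and \eqref{eq:ent} give
\[ \|X\|_{n_jX}\leq\frac{H((n_j+1)X)-H(X)}{n_j}=O(dj^{-2}2^{-j}). \]
Write $n_jX=(y\mid v)$. Let $x_w$ and $y_v$ denote independent
variables with the conditional laws of $x$ and $y$. For $z$ in the
support of $x_w$, put
\[ f_j(z,w)=\E_v\,D_{\mathrm{KL}}(z+y_v\,\|\,x_w+y_v)\geq0. \]
Then $\E f_j(x,w)=\|X\|_{n_jX}$. Call $(z,w)$ \emph{good} if
$\sum_j2^jf_j(z,w)\leq C_2d$. By Markov's inequality, $(x,w)$ is good
with probability at least $1/2$ when $C_2=C_2(\epsilon)$ is large
enough. Let $B_w=\{z:(z,w)\text{ is good}\}$.

\begin{lemma}\label{lem:count}
For every $w$ and every $n\geq1$,
\[ |n(B_w-B_w)|\leq e^{O(d)}n^{(1+6\epsilon)d}|A|. \]
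\end{lemma}

\begin{proof}
Assume that $B_w$ is nonempty, and choose $j$ with $2n\leq2^j<4n$. Let
$z$ be uniform on $n(B_w-B_w)$. Write $z=\sum_{i=1}^{2n}(-1)^iz_i$,
where each $z_i\in B_w$ is a function of $z$. Take copies
$(y_i\mid v_i)$ of $n_jX$, independent of each other and of $z$, and
write $\mathbf v=(v_i)$.

The variables $z_i+y_i$ are independent given $z$ and $\mathbf v$.
Moreover, mutual information is at most the average divergence from
any fixed reference law. Hence
\[ I\big(z;(z_i+y_i)_i\mid\mathbf v\big)\leq\sum_iI(z;z_i+y_i\mid v_i)
\leq\sum_i\E f_j(z_i,w)\leq C_2d. \]
These variables determine $z+\sum(-1)^iy_i$. So, by the symmetry of
$X$, the left side is at least $H(z)-H(2nn_jX)$. Since
$2nn_j\leq8n^2j^3$, \eqref{eq:ent} gives
\[ H(z)\leq\log|A|+(1+5\epsilon)d\log n+O(d+d\log j). \]
The lemma follows, because $j=O(\log2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
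Let $u$ be uniform on $A_0$ and independent of $(x,w)$. By symmetry
and \eqref{eq:chain},
\[ H(u\mid u-x,w)=\log|A_0|-\|U_{A_0}\|_X\geq\log|A_0|-O(d). \]
Conditioning further on whether $(x,w)$ is good loses at most
$\log2$. The good event has probability at least $1/2$, and every
conditional law of $u$ has entropy at most $\log|A_0|$. So there are
values $x_0$ of $u-x$ and $w_0$ of $w$ such that, given these values
and the good event, $u$ has entropy at least $\log|A_0|-O(d)$. Under
this conditioning $u$ lies in
\[ A'=A_0\cap(x_0+B_{w_0}). \]
Therefore $|A'|\geq e^{-O(d)}|A|$.

Put $S_0=A'-A'$. Lemma \ref{lem:count} gives
\[ |nS_0|\leq e^{O(d)}n^{(1+6\epsilon)d}|A|
\leq e^{O(d)}n^{(1+6\epsilon)d}|S_0|\qquad(n\geq1). \]
Thus $|mS_0|\,m^{-(1+7\epsilon)d}$ attains its maximum at some
positive integer $m$. Comparison with $m=1$ gives
$m^{\epsilon d}\leq e^{O(d)}$, so $m=O(1)$. The set $S=mS_0$ then has
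$|S|\leq e^{O(d)}|A|$, and maximality gives
$|nS|\leq n^{(1+7\epsilon)d}|S|$ for all $n\geq1$. Replacing
$\epsilon$ by $\epsilon/7$ completes the proof.
\end{proof}

\end{document}
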